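\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{revisited}[1]
  {\par\medskip\noindent\textbf{Theorem~\ref{#1}} (Revisited)\textbf{.}\itshape}
  {\par\medskip}

\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\lp}{\mathrm{LP}}
\newcommand{\sdp}{\mathrm{SDP}}
\newcommand{\E}{\mathbb{E}}

\title{Almost Linear Integrality Gaps for Directed Steiner Forest via Twisted Lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The \emph{directed Steiner forest problem} asks for a cheapest subgraph of a
directed graph that connects given source--sink pairs. We show that the
integrality gap of its standard flow relaxation is $n^{1-o(1)}$ on graphs with
$n$ nodes. This determines the exponent of the gap, for which the previous lower
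bound was $1/2$. The result holds even on acyclic graphs of maximum degree three
with costs $0$ and~$1$.

On the same instances, level $d$ of the \emph{Lasserre hierarchy} over the edge
variables has gap at least $n^{1-o(1)}/d$. Here the previous exponent was
$1/16$.

Finally, we carry the almost linear gap over to \emph{shallow-light Steiner
networks}, \emph{networks with bounded pairwise distances} and
\emph{minimum-cost spanners}, in both directed and undirected graphs with unit
edge lengths.
\end{abstract}

\section{Introduction}

Our subject is the basic multi-pair connectivity problem in directed graphs.

\begin{definition}[Directed Steiner Forest]\label{def:dsf}
An instance consists of a directed graph $G=(V,E)$, edge costs
$c\colon E\to\mathbb{R}_{\geq0}$, and node pairs $(s_1,t_1),\dots,(s_k,t_k)$.
The goal is a subgraph of minimum cost that contains an $s_i$-$t_i$ path for
every~$i$.
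\end{definition}

We write $n:=|V|$, $m:=|E|$ and $[z]:=\{1,\dots,z\}$, and $\log$ is the binary
logarithm. Let $\mathcal{P}_i$ be the set of \emph{admissible} paths of
pair~$i$; for now these are all $s_i$-$t_i$ paths. The standard relaxation is the
\emph{flow LP}
\begin{equation}\label{eq:lp}
\begin{aligned}
\min\ \sum\nolimits_{e\in E}c_ex_e\quad&\text{s.t.}\\
\sum\nolimits_{P\in\mathcal{P}_i}f_P&\geq1&&\forall i\in[k],\\
\sum\nolimits_{P\in\mathcal{P}_i:\,e\in P}f_P&\leq x_e&&\forall i\in[k],\ e\in E,\\
x,f&\geq0.
\end{aligned}
\end{equation}
It is equivalent to the usual cut LP. We denote its value by $\lp$ and the cost
of an optimum subgraph by $\opt$. The \emph{integrality gap} is the largest
possible value of $\opt/\lp$.

Directed Steiner forest can be approximated within
$O(k^{1/2+\varepsilon})$~\cite{CEGS11}. Feldman, Kortsarz and
Nutov~\cite{FKN12} gave the first ratio sublinear in~$n$, and Berman et
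al.~\cite{BBMRY13} improved it to $O(n^{2/3+\varepsilon})$. These algorithms
round linear programs, but their analyses also use the structure of an integral
optimum, so they do not bound the gap of~\eqref{eq:lp}. Independent rounding
gives an upper bound of $O(n\log n)$. The largest lower bounds that we know of
have exponent $1/2$: Bodwin, Hoppenworth and Trabelsi~\cite{BHT23} obtain
$n^{1/2-o(1)}$ from extremal path systems. For a single source, Li and
Laekhanukit~\cite{LL22} prove $\Omega(n^{0.0418})$.

We close this range (Section~\ref{sec:dsf}). The exponent is~$1$.

\begin{theorem}\label{thm:main}
The integrality gap of the flow LP for directed Steiner forest is $n^{1-o(1)}$.
\end{theorem}

Thus no algorithm, whatever its running time, has a guarantee of
$O(n^{1-\varepsilon})$ relative to the flow LP. The gap is polynomially larger
than the ratios attainable in polynomial time.

In our construction a pair corresponds to a direction in a grid, and its paths
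are parallel lines that together fill much of the grid. Placing the directions on
a sphere excludes all other paths. This device is due to Behrend~\cite{Beh46}. It
underlies the graphs of Ruzsa and Szemer\'edi~\cite{RS78}, and related convexity
arguments are used by Hesse~\cite{Hes03} and by Alon, Moitra and
Sudakov~\cite{AMS12}. The LP spreads the flow of each pair over its lines and
pays very little. An integral solution has to contain a whole line in every
direction. Showing that such a set is large is a form of the difficult arithmetic
Kakeya problem~\cite{KT99}.

Our main step is a way around this problem. We cut each position into digits and
permute every digit at random, using a permutation that depends on the
\emph{earlier} digits of the direction. The sphere argument still applies, one
digit after another, and there is now enough randomness for a union bound over
all cheap solutions. The union bound is in the style of existence proofs for
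randomness extractors; see~\cite{DW11} for the connection between these and
Kakeya sets.

The resulting graphs are dense, so they leave room for a better bound in terms of
the number of edges. We rule this out as well (Section~\ref{sec:sparse}).

\begin{theorem}\label{thm:sparse}
The gap is $n^{1-o(1)}$ even on acyclic graphs of maximum degree three with costs
in $\{0,1\}$.
\end{theorem}

The union of cheapest paths for the $k$ pairs costs at most $k\cdot\lp$, and our
instances have $k\leq n$. Hence a single family attains the optimal exponent in
each of $n$, $m$ and~$k$.

Dinitz, Nazari and Zhang~\cite{DNZ19} study how much semidefinite strengthening
can help. They project~\eqref{eq:lp} onto the edge variables and apply the
Lasserre hierarchy. For directed Steiner forest they prove a gap of
$n^{1/16-\Theta(\varepsilon)}$ at level $n^{\Omega(\varepsilon)}$. For the same
relaxation we show the following (Section~\ref{sec:lasserre}).

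\begin{theorem}\label{thm:lasserre}
For every $d\geq1$, level $d$ of the Lasserre hierarchy over the edge variables
has integrality gap at least $n^{1-o(1)}/d$.
\end{theorem}

Lastly (Section~\ref{sec:distance}), we turn to problems with distance bounds.

\begin{definition}[Network Design with a Hop Bound]\label{def:hop}
An instance consists of a directed or undirected graph with non-negative edge
costs, a set of node pairs, and an integer~$D$. A path between a pair is
admissible if it has at most $D$ edges. The goal is a subgraph of minimum cost
with an admissible path for every pair. We distinguish three problems:
\begin{itemize}
\item \emph{shallow-light Steiner network}, where the pairs are arbitrary;
\item \emph{bounded pairwise distances}, where all node pairs are required;
\item \emph{minimum-cost $D$-spanner}, where the pairs are the edges of the
graph.
\end{itemize}
\end{definition}

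Dodis and Khanna~\cite{DK99} give an $O(n\log D)$-approximation for bounded
pairwise distances. Dinitz and Krauthgamer~\cite{DK11} introduced
LP~\eqref{eq:lp} for spanners and proved a gap of about $n^{1/3}$ for directed
spanners with unit costs. The Lasserre bound of~\cite{DNZ19} quoted above also
holds for shallow-light Steiner networks. For general costs we again determine
the exponent.

\begin{theorem}\label{thm:distance}
For each problem of Definition~\ref{def:hop}, directed or undirected, the
integrality gap of the flow LP is $n^{1-o(1)}$. For every $\varepsilon>0$ it is
$\Omega(n^{1-\varepsilon})$ already for a constant $D=O(\varepsilon^{-3})$.
\end{theorem}

\section{Directed Steiner Forest}\label{sec:dsf}

We first record two simple facts about the LP. We then build a layered graph in
which every pair has many disjoint paths, and show that the paths of different
pairs cannot be chosen to overlap much.

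\subsection{Fractional Solutions}

This subsection applies to both Definitions~\ref{def:dsf} and~\ref{def:hop}. We
call an edge \emph{free} if it costs $0$, and a \emph{toll} if it costs~$1$.

\begin{definition}
An instance is \emph{$w$-wide} if every pair has a list of $w$ admissible paths
that use only free edges and tolls, such that each toll lies on at most one path
of the list.
\end{definition}

A list may repeat a path without tolls. So a pair that has a free admissible path
meets the condition for every~$w$.

\begin{lemma}\label{lem:wide}
A $w$-wide instance with $\Gamma$ tolls has $\lp\leq\Gamma/w$.
\end{lemma}
\begin{proof}
Set $x_e=1$ on free edges, $x_e=1/w$ on tolls, and $x_e=0$ elsewhere. For every
pair, send $1/w$ units of flow along each entry of its list.
\end{proof}

The upper bound is the standard combination of independent rounding with a count
of cuts (cf.~\cite{DK99,BBMRY13}). We include it for completeness.

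\begin{lemma}\label{lem:upper}
Every feasible instance has $\opt\leq O(n\log n)\cdot\lp$.
\end{lemma}
\begin{proof}
We may assume $D\leq n-1$, and directed Steiner forest is the case $D=n-1$. Let
$x$ be optimal and $\gamma:=n\ln(n+1)+2$. Form a subgraph $G'$ by keeping each
edge $e$ independently with probability $\min\{1,\gamma x_e\}$.

Consider a map $\varphi\colon V\to\{0,\dots,D+1\}$ with $\varphi(s_i)=0$ and
$\varphi(t_i)=D+1$ for some~$i$. Let $C_\varphi$ be the set of edges that can be
traversed so that $\varphi$ grows by at least~$2$. Every path of $\mathcal{P}_i$
meets $C_\varphi$. Hence $\sum_{e\in C_\varphi}x_e\geq1$, and $G'$ misses
$C_\varphi$ with probability at most $\exp(-\gamma)$. There are at most $(n+1)^n$
maps. By a union bound and Markov's inequality, some outcome $G'$ meets every
$C_\varphi$ and costs at most $2\gamma\cdot\lp$.

This $G'$ is feasible. If it had no admissible path for pair $i$, it would miss
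$C_\varphi$ for $\varphi(v):=\min\{\mathrm{dist}_{G'}(s_i,v),D+1\}$.
\end{proof}

\subsection{Twisted Lines}\label{sec:lines}

\paragraph{Parameters.}
Fix integers $r\geq4$, $L\geq1$ and $M\geq\max\{r,3L\}$. Put
\[
\tau:=2rL,\qquad h:=\tau L=2rL^2,
\]
and let $H$ be a positive multiple of~$h$. Further, put
\[
U:=[(H+1)M]^r,\qquad N:=|U|,\qquad Q:=M^{r-3},\qquad q:=Q^L,
\]
and $K:=N/Q=(H+1)^rM^3$.

The inner product of two vectors of $[M]^r$ lies in $[rM^2]$, and
$M^r/(rM^2)\geq Q$. By the pigeonhole principle we can therefore fix
\begin{itemize}
\item a set $A\subseteq[M]^r$ of $Q$ vectors of the same Euclidean norm, and
\item for each $\alpha\in A$, a set $B_\alpha\subseteq[M]^r$ of $Q$ vectors on
which $\langle\alpha,\cdot\rangle$ is constant.
\end{itemize}
For $\alpha\in A$, $\beta\in B_\alpha$ and $\ell\in[H]$, the point
$\beta+\ell\alpha$ lies in~$U$.

\paragraph{The Graph.}
A \emph{demand} is a tuple $a=(a_1,\dots,a_L)\in A^L$, so there are $q$ demands.
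We call the entries of a tuple its \emph{digits}. We write $a_{<j}$ and
$a_{\leq j}$ for the first $j-1$ and the first $j$ digits. For every $\ell\in[H]$
and every prefix $p\in A^0\cup\dots\cup A^{L-1}$, let $\pi_{\ell,p}$ be a
permutation of~$U$. These permutations will be chosen in Lemma~\ref{lem:catch}.

The first layer of the graph has a source $s_a$ for each demand~$a$. It is
followed by the \emph{inner layers} $\{\ell\}\times U^L$ for $\ell\in[H]$, and by
a last layer with a sink $t_a$ for each demand. For a demand $a$, a tuple
$b\in B_{a_1}\times\dots\times B_{a_L}$ and $\ell\in[H]$, define
$v_\ell(a,b)\in U^L$ by
\[
v_\ell(a,b)_j:=\pi_{\ell,a_{<j}}(b_j+\ell a_j)\qquad(j\in[L]).
\]
The directed path
\[
s_a,\ (1,v_1(a,b)),\ \dots,\ (H,v_H(a,b)),\ t_a
\]
is a \emph{line} of~$a$. The edge set of the graph is the union of all lines.

For fixed $a$ and $\ell$ the map $b\mapsto v_\ell(a,b)$ is injective. Hence every
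demand has $q$ lines, and no two of them share an inner node. Lines of different
demands do meet, but a pair cannot make use of this.

\begin{lemma}\label{lem:lines}
For any choice of the permutations, every $s_a$-$t_a$ path is a line of~$a$.
\end{lemma}
\begin{proof}
Let $(1,u_1),\dots,(H,u_H)$ be the inner nodes of the path. Only lines of $a$
contain $s_a$ or $t_a$, so $u_1=v_1(a,b)$ and $u_H=v_H(a,b')$ for some $b,b'$.
For each $\ell<H$, fix a demand $a^{(\ell)}$ that has a line containing the edge
from $(\ell,u_\ell)$ to $(\ell+1,u_{\ell+1})$.

We show by induction on $j$ that $a^{(\ell)}_j=a_j$ for all $\ell<H$. Assume
$a^{(\ell)}_{<j}=a_{<j}$ for all $\ell<H$, which is vacuous for $j=1$. Put
$w_\ell:=\pi_{\ell,a_{<j}}^{-1}\bigl((u_\ell)_j\bigr)$. By the assumption, all
the lines involved use these same permutations in digit~$j$. Therefore
\[
w_1=b_j+a_j,\qquad w_{\ell+1}-w_\ell=a^{(\ell)}_j,\qquad w_H=b'_j+Ha_j.
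\]
Since $\langle a_j,b_j\rangle=\langle a_j,b'_j\rangle$, we get
\[
\sum_{\ell=1}^{H-1}\langle a_j,a^{(\ell)}_j\rangle
=\langle a_j,w_H-w_1\rangle=(H-1)\|a_j\|^2.
\]
All vectors of $A$ have the same norm. So each summand is at most $\|a_j\|^2$,
with equality only if $a^{(\ell)}_j=a_j$. This completes the induction step. It
also gives $w_\ell=b_j+\ell a_j$, that is, $(u_\ell)_j=v_\ell(a,b)_j$ for all
$\ell\in[H]$. As this holds for every $j$, the path is a line of~$a$.
\end{proof}

\subsection{Integral Solutions and Overall Bound}

Partition $[H]$ into intervals of length $h$, called \emph{blocks}. Let $I$ be a
block. A node set $F\subseteq I\times U^L$ \emph{serves} a demand if it contains
all $h$ nodes in $I\times U^L$ of some line of that demand. We will show that $F$
serves at most $Q|F|$ demands. We first treat sets that restrict a single digit.

\begin{definition}
Let $I$ be a block and $j\in[L]$. The \emph{parent} of $(\ell,u)\in I\times U^j$
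is $(\ell,u_{<j})$. A set $T\subseteq I\times U^j$ is a \emph{trap of depth $j$}
if no more than $Q$ of its elements have the same parent. It \emph{catches} a
prefix $p\in A^{j-1}$ if there are a demand $a$ with $a_{<j}=p$ and a tuple
$b\in B_{a_1}\times\dots\times B_{a_L}$ such that
\[
(\ell,v_\ell(a,b)_{\leq j})\in T\quad\text{for at least $\tau$ indices $\ell\in I$.}
\]
\end{definition}

\begin{lemma}\label{lem:catch}
The permutations can be chosen so that every trap $T$, of any depth and in any
block, catches at most $|T|$ prefixes.
\end{lemma}
\begin{proof}
Choose all permutations uniformly and independently. The empty trap catches
nothing. Fix a trap $T\subseteq I\times U^j$ of size $z\geq1$, and condition on
all permutations whose prefix has fewer than $j-1$ digits.

Fix $p\in A^{j-1}$. For a demand $a$ with $a_{<j}=p$, the tuples
$v_\ell(a,b)_{\leq j}$ depend on $(a,b)$ only through $a_j$ and $b_1,\dots,b_j$.
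There are $Q^{j+1}$ choices for these, and we fix one. The conditioning
determines the first $j-1$ digits of each $v_\ell(a,b)$. Digit $j$ equals
$\pi_{\ell,p}(b_j+\ell a_j)$, which is uniform on $U$ and independent for
different~$\ell$. At most $Q$ of its $N$ values put
$(\ell,v_\ell(a,b)_{\leq j})$ into~$T$. Since
$\binom h\tau\leq(3h/\tau)^\tau=(3L)^\tau\leq M^\tau$, the probability that $T$
catches $p$ is at most
\[
Q^{j+1}\binom h\tau K^{-\tau}\leq Q^{L+1}(M/K)^\tau=:\eta.
\]

Under the conditioning, this event depends only on the permutations
$\pi_{\ell,p}$ with $\ell\in I$. The events for different $p$ are thus
independent. There are at most $Q^{L-1}$ prefixes $p$, so $T$ catches $z$ or more
of them with probability at most $(Q^{L-1}\eta)^z$. This bound then also holds
without the conditioning.

A nonempty trap determines its block, so there are at most $L(HN^L)^z$ traps of
size~$z$. The probability that some trap violates the claim is therefore at most
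$\sum_{z\geq1}\xi^z$, where $\xi:=LHN^LQ^{L-1}\eta$. From $K=(H+1)^rM^3$ we have
\[
Q\leq N\leq K^{r/3},\qquad M/K\leq K^{-2/3},\qquad K>3LH.
\]
With $\tau=2rL$ these give
\[
\xi\leq LH\,N^{3L}K^{-2\tau/3}\leq LH\,K^{-rL/3}\leq LH/K<1/3.
\]
The sum is less than $1/2$, so a suitable choice exists.
\end{proof}

From now on the permutations are fixed as in Lemma~\ref{lem:catch}. To handle an
arbitrary node set, we decompose it into one trap of each depth.

\begin{lemma}\label{lem:serve}
For every block $I$, every set $F\subseteq I\times U^L$ serves at most $Q|F|$
demands.
\end{lemma}
\begin{proof}
Put $F_L:=F$. For $j=L,\dots,1$, let $F_{j-1}\subseteq I\times U^{j-1}$ consist
of the elements that are the parent of more than $Q$ elements of~$F_j$. Let $T_j$
consist of the elements of $F_j$ whose parent is not in $F_{j-1}$. Then $T_j$ is
a trap of depth $j$, and $|F_j|\geq|T_j|+Q|F_{j-1}|$. Iterating this inequality
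yields
\begin{equation}\label{eq:peel}
|F|\geq Q^L|F_0|+\sum_{j=1}^LQ^{L-j}|T_j|.
\end{equation}
If $F_0\neq\emptyset$, then $|F|$ is at least the total number of demands and we
are done.

Assume $F_0=\emptyset$. Starting from any $(\ell,u)\in F$ and passing to parents,
we reach a depth $j\geq1$ with $(\ell,u_{\leq j})\in F_j$ and
$(\ell,u_{<j})\notin F_{j-1}$. This means $(\ell,u_{\leq j})\in T_j$.

Now let $F$ serve the demand $a$, and apply this to the $h=\tau L$ nodes of the
corresponding line. Some depth $j$ occurs for at least $\tau$ of them, so $T_j$
catches $a_{<j}$. The trap $T_j$ catches at most $|T_j|$ prefixes, and each of
them extends to $Q^{L-j+1}$ demands. By~\eqref{eq:peel}, the number of served
demands is at most $\sum_jQ^{L-j+1}|T_j|\leq Q|F|$.
\end{proof}

\paragraph{The Basic Instance.}
Take $H=h$, so that there is a single block. Replace each inner node $v$ by a
toll $(v^-,v^+)$, where $v^-$ receives the edges entering $v$ and $v^+$ those
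leaving~$v$. All other edges are free, and the pairs are the $(s_a,t_a)$. We call
this the \emph{basic instance}. It is acyclic and has between $hN^L$ and $4hN^L$
nodes. It has $\Gamma=hN^L$ tolls, and the lines show that it is $q$-wide.

By Lemma~\ref{lem:lines}, the nodes whose tolls lie in a feasible subgraph serve
all $q$ demands. Lemmas~\ref{lem:wide} and~\ref{lem:serve} thus give
\begin{equation}\label{eq:basic}
\lp\leq\Gamma/q=hK^L,\qquad\opt\geq q/Q=Q^{L-1}.
\end{equation}

\begin{revisited}{thm:main}
For all sufficiently large $n$ there is an instance of directed Steiner forest on
an acyclic graph with at most $n$ nodes and costs in $\{0,1\}$ such that
\[
\opt/\lp\geq n\big/2^{O((\log n)^{2/3}\log\log n)}.
\]
Every feasible instance has $\opt\leq O(n\log n)\cdot\lp$.
\end{revisited}
\begin{proof}
The upper bound is Lemma~\ref{lem:upper}. For the lower bound let $L\geq4$,
$r:=L$ and $M:=2^L$. Then $h=2L^3$, and
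\[
\log Q=L^2-3L,\qquad\log K=O(L\log L),\qquad\log N=L^2+O(L\log L).
\]
The number $n_L$ of nodes of the basic instance satisfies
$\log n_L=L^3+O(L^2\log L)$. By~\eqref{eq:basic},
$\log(\opt/\lp)\geq L^3-O(L^2\log L)$. Given $n$, take the largest $L$ with
$n_L\leq n$. Since $n<n_{L+1}$, also $\log n=L^3+O(L^2\log L)$, and the claim
follows.
\end{proof}

\section{Graphs of Bounded Degree}\label{sec:sparse}

We take a product of $g$ graphs from Section~\ref{sec:lines} in which only one
factor moves at a time. Moving the factors alternately is an idea of
Hesse~\cite{Hes03}. The degrees are then bounded by the size of a single factor.
To preserve Lemma~\ref{lem:serve}, we advance the factors like the wheels of a
counter: each factor runs through a whole block while the earlier factors stand
still.

\subsection{Construction}

Fix $r,L,M$ and an integer $g\geq1$. For $i\in[g]$, let $G_i$ be the graph of
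Section~\ref{sec:lines} with $H=h^i$ and with permutations as in
Lemma~\ref{lem:catch}. The numbers $h$, $Q$ and $q$ are the same for all factors.
In this section $N$ and $K$ denote the values for $G_g$, which are the largest.
We label the inner layers of $G_i$ by the strings in $[h]^i$, in lexicographic
order. A block of $G_i$ then consists of the $h$ layers whose labels extend a
given string in $[h]^{i-1}$.

A \emph{position} is a choice of one layer in each factor. A string
$\sigma\in[h]^g$ defines the \emph{marked} position
$(\sigma_{\leq1},\dots,\sigma_{\leq g})$. List first the position consisting of
the source layers, then the marked positions in lexicographic order of $\sigma$,
and finally the position consisting of the sink layers. No factor moves backwards
along this list. We can therefore insert unmarked positions so that, from each
position to the next, exactly one factor advances, and by exactly one layer.

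The product graph has one layer for each position of the refined list, namely the
Cartesian product of the $g$ chosen layers. If factor $i$ advances between two
consecutive positions, we join two tuples of these layers when their $i$th
entries form an edge of $G_i$ and all other entries agree. For each tuple
$\mathbf{a}=(a^1,\dots,a^g)$ of demands there is a pair with source
$(s_{a^1},\dots,s_{a^g})$ and sink $(t_{a^1},\dots,t_{a^g})$.

Finally, we replace every node $v$ by a directed path. This path has one node for
each edge entering $v$, then two nodes $v^-$ and $v^+$, and then one node for
each edge leaving~$v$. Every edge is attached to the two nodes reserved for it,
and a pair $(s,t)$ becomes $(s^-,t^+)$. The edge $(v^-,v^+)$ is a toll if $v$ lies
in a marked layer, and all other edges are free. The resulting graph is acyclic,
and every node is incident to at most three edges. The paths of each pair
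correspond one-to-one to its paths in the product graph.

\subsection{Analysis}

\begin{lemma}\label{lem:product}
The instance is $q^g$-wide. A subgraph that connects $\kappa$ pairs costs at
least $\kappa/Q^g$.
\end{lemma}
\begin{proof}
A path for the pair $\mathbf{a}$ projects to an $s_{a^i}$-$t_{a^i}$ path in each
$G_i$, and this is a line by Lemma~\ref{lem:lines}. Conversely, any choice of one
line of each $a^i$ gives a path for $\mathbf{a}$. Two different choices use
different lines in some factor, and these lines share no inner node. In a marked
layer all entries are inner nodes, so the two paths share no toll. Hence the
instance is $q^g$-wide.

Now let a subgraph connect a set $S$ of $\kappa$ pairs. For each
$\mathbf{a}\in S$ fix a path in the subgraph. For $\sigma\in[h]^i$, let
$u^i(\mathbf{a},\sigma)$ be the node in layer $\sigma$ of the projection of this
path to~$G_i$. For $0\leq i\leq g$ define
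\[
S_i:=\bigl\{\bigl(\sigma;\,u^1(\mathbf{a},\sigma_{\leq1}),\dots,
u^i(\mathbf{a},\sigma_{\leq i});\,a^{i+1},\dots,a^g\bigr):
\mathbf{a}\in S,\ \sigma\in[h]^i\bigr\}.
\]
Then $|S_0|=\kappa$. The elements of $S_g$ are distinct nodes of marked layers
whose tolls lie in the subgraph. So it suffices to prove $|S_{i-1}|\leq Q|S_i|$
for $i\in[g]$.

Fix a string $\sigma'\in[h]^{i-1}$, nodes $u^1,\dots,u^{i-1}$, and demands
$a^{i+1},\dots,a^g$. Let $F$ be the set of nodes $u$ of $G_i$ such that
\[
(\sigma;\,u^1,\dots,u^{i-1},u;\,a^{i+1},\dots,a^g)\in S_i
\]
for some $\sigma\in[h]^i$ extending $\sigma'$. The set $F$ lies in the block of
$G_i$ given by $\sigma'$, and $u$ determines~$\sigma$. Suppose that a demand
$a^i$ satisfies
\[
(\sigma';\,u^1,\dots,u^{i-1};\,a^i,a^{i+1},\dots,a^g)\in S_{i-1},
\]
and let $\mathbf{a}\in S$ be a pair that gives this element. Then
$u^i(\mathbf{a},\sigma)\in F$ for all $h$ extensions $\sigma$ of~$\sigma'$. These
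nodes lie on one line of $a^i$, so $F$ serves~$a^i$. By Lemma~\ref{lem:serve},
there are at most $Q|F|$ such demands~$a^i$. Summing over all choices of the fixed
data gives $|S_{i-1}|\leq Q|S_i|$.
\end{proof}

\begin{revisited}{thm:sparse}
There is a function $\Lambda=2^{O((\log n)^{4/5}\log\log n)}$ with the following
property. For all sufficiently large $n$ there is an instance on an acyclic graph
with at most $n$ nodes, maximum degree three, costs in $\{0,1\}$ and
$k\geq n/\Lambda$ pairs, such that $\lp\leq\Lambda$ and connecting any $\kappa$
pairs costs at least $\kappa/\Lambda$. In particular, $\opt/\lp\geq n/\Lambda^3$.
\end{revisited}
\begin{proof}
Let $L\geq4$, $r:=g:=L$ and $M:=2^{L^2}$. Then $\log(h^g)=O(L\log L)$, and
\[
\log Q=L^3-3L^2,\qquad\log K=O(L^2\log L),\qquad\log N=L^3+O(L^2\log L).
\]
The product graph has at most $3gh^g$ layers. Each has at most $N^{Lg}$ nodes,
and every out-degree is at most~$N^L$. The number $n_L$ of nodes of the final
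graph thus lies between $k=q^g$ and $O(gh^gN^{L(g+1)})$. So both $\log k$ and
$\log n_L$ equal $L^5\pm O(L^4\log L)$.

There are $\Gamma\leq h^gN^{Lg}$ tolls. Lemmas~\ref{lem:wide}
and~\ref{lem:product} give
\[
\lp\leq\Gamma/q^g\leq h^gK^{Lg}=2^{O(L^4\log L)},
\]
and the factor $Q^g$ in Lemma~\ref{lem:product} is at most $2^{L^4}$. Given $n$,
take the largest $L$ with $n_L\leq n$. Then $\log n=L^5\pm O(L^4\log L)$, and all
claims hold with $\Lambda=2^{O(L^4\log L)}$.
\end{proof}

\section{The Lasserre Hierarchy}\label{sec:lasserre}

We use the formulation of Dinitz, Nazari and Zhang~\cite{DNZ19}. Let
$\mathcal{Z}_i$ be the set of vectors $z\in[0,1]^E$ with $\sum_{e\in P}z_e\geq1$
for all $P\in\mathcal{P}_i$. The projection of~\eqref{eq:lp} onto the edge
variables is described by $x\geq0$ and the inequalities $\sum_ez_ex_e\geq1$ for
$i\in[k]$ and $z\in\mathcal{Z}_i$. Level $d$ of the hierarchy has variables $y_J$
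indexed by edge sets~$J$. It minimizes $\sum_ec_ey_{\{e\}}$ subject to
$y_\emptyset=1$ and
\begin{align}
\bigl(y_{J\cup J'}\bigr)_{|J|,|J'|\leq d+1}&\succeq0,\label{eq:moment}\\
\Bigl(\sum\nolimits_ez_ey_{J\cup J'\cup\{e\}}-y_{J\cup J'}\Bigr)_{|J|,|J'|\leq d}
&\succeq0\qquad\forall i\in[k],\ z\in\mathcal{Z}_i.\label{eq:slack}
\end{align}
We denote its value by $\sdp_d$. On a wide instance we will satisfy these
constraints with the moments of a product distribution. We need the following
estimate, whose proof uses the standard $p$-biased Fourier expansion.

\begin{lemma}\label{lem:fourier}
Let $(X_e)$ be a finite family of independent $\{0,1\}$-valued random variables
with mean $p\in(0,1)$, and let $C$ be a set of $w$ indices. Every real polynomial
$f$ of degree at most $d$ satisfies
\[
\E\Bigl[f(X)^2\sum\nolimits_{e\in C}X_e\Bigr]\geq(pw/2-d)\,\E\bigl[f(X)^2\bigr].
\]
\end{lemma}
\begin{proof}
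Write $\|f\|^2:=\E[f(X)^2]$ and $\chi_e:=(X_e-p)/\sqrt{p(1-p)}$. The products
$\prod_{e\in J}\chi_e$ are orthonormal, and $f$ is a linear combination of those
with $|J|\leq d$. For each $e$ write $f=f'_e+\chi_ef''_e$, where $f'_e$ and
$f''_e$ do not depend on~$X_e$. Then $\|f\|^2=\|f'_e\|^2+\|f''_e\|^2$ and
$\sum_e\|f''_e\|^2\leq d\|f\|^2$.

If $X_e=1$, then $\chi_e=\sqrt{(1-p)/p}$. Using
$\|u+v\|^2\geq\frac12\|u\|^2-\|v\|^2$, we obtain
\begin{align*}
\E\bigl[X_ef(X)^2\bigr]&=\bigl\|\sqrt p\,f'_e+\sqrt{1-p}\,f''_e\bigr\|^2\\
&\geq\frac p2\|f'_e\|^2-(1-p)\|f''_e\|^2\geq\frac p2\|f\|^2-\|f''_e\|^2.
\end{align*}
Summing over $e\in C$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:sdp}
A $w$-wide instance with $\Gamma$ tolls has $\sdp_d\leq2(d+1)\Gamma/w$.
\end{lemma}
\begin{proof}
Put $p:=2(d+1)/w$. If $p\geq1$, take the integral solution consisting of all free
edges and all tolls. Otherwise define a random vector $X\in\{0,1\}^E$ as follows.
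On the tolls its entries are independent with mean~$p$. It is $1$ on free edges
and $0$ on all remaining edges. Put $y_J:=\E[\prod_{e\in J}X_e]$. The objective
value is $p\Gamma$. The $y_J$ are moments of a distribution on $\{0,1\}^E$, so
they satisfy~\eqref{eq:moment} and also the lifts of the bounds
$0\leq x_e\leq1$.

Constraint~\eqref{eq:slack} says that
\begin{equation}\label{eq:goal}
\E\Bigl[\Bigl(\sum\nolimits_ez_eX_e-1\Bigr)f(X)^2\Bigr]\geq0
\end{equation}
for every polynomial $f$ of degree at most~$d$. Let
$\delta:=1-\sum_{e\text{ free}}z_e$. If $\delta\leq0$, then~\eqref{eq:goal} is
clear, so assume $\delta>0$.

Each of the $w$ listed paths of pair $i$ has $z$-weight at least $\delta$ on its
tolls. Independently of $X$, choose one toll from each path, with probability
proportional to~$z_e$. The paths share no tolls, so we obtain a random set $C$ of
exactly $w$ tolls, and every toll satisfies $z_e\geq\delta\Pr[e\in C]$. For every
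value of $X$ it follows that
\[
\sum\nolimits_ez_eX_e-1=\sum\nolimits_{e\text{ toll}}z_eX_e-\delta
\geq\delta\cdot\E_C\Bigl[\sum\nolimits_{e\in C}X_e-1\Bigr].
\]
Multiply by $f(X)^2$ and take the expectation over~$X$. Since $pw/2-d=1$,
Lemma~\ref{lem:fourier} shows that every $C$ contributes a non-negative amount.
This proves~\eqref{eq:goal}.
\end{proof}

\begin{revisited}{thm:lasserre}
The instances of Theorems~\ref{thm:main} and~\ref{thm:sparse} satisfy
$\opt/\sdp_d\geq n^{1-o(1)}/d$ for all $d\geq1$. The $o(1)$ term does not depend
on~$d$.
\end{revisited}
\begin{proof}
In both proofs the instance is $w$-wide with $\Gamma$ tolls, and we showed
$\opt\geq n^{1-o(1)}\Gamma/w$. Now apply Lemma~\ref{lem:sdp}.
\end{proof}

The theorem concerns this formulation only. We make no claim about hierarchies
that also lift the flow variables or a bound on the total cost.

\section{Conclusions: Bounded Distances and Spanners}\label{sec:distance}

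We finish with the problems of Definition~\ref{def:hop}. The basic instance has
layers $0,\dots,D$, where $D:=2h+1$. The sources form layer $0$, the sinks form
layer $D$, and every edge leads from one layer to the next. We use $D$ as the hop
bound. An $s_a$-$t_a$ path with at most $D$ edges must then gain one layer with
every edge, even if directions are ignored. This allows us to add free edges that
satisfy all other pairs.

\begin{lemma}\label{lem:transfer}
For each problem of Definition~\ref{def:hop}, directed or undirected, there is a
$q$-wide instance with hop bound $D=2h+1$ that has $\Theta(hN^L)$ nodes, $hN^L$
tolls, and $\opt\geq Q^{L-1}$.
\end{lemma}
\begin{proof}
We start from the basic instance and, in the undirected case, forget the
directions. We will not add any tolls, and the lines remain admissible.

\emph{Shallow-light Steiner network.} The admissible $s_a$-$t_a$ paths are
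exactly the directed ones of the basic instance, so~\eqref{eq:basic} applies.

\emph{Bounded pairwise distances.} Consider first the undirected case. Let $S$ be
a set of sources and $T$ a set of sinks. An \emph{$(S,T)$-rail} is a path on new
nodes, one in each of the layers $1,\dots,D-1$, whose first node is joined to all
of $S$ and whose last node is joined to all of~$T$. We add one rail with $S$ the
set of all sources and $T=\emptyset$, and one with $S=\emptyset$ and $T$ the set
of all sinks. Next, we number the demands using $\lceil\log q\rceil$ bits. For
every bit position and each $\beta\in\{0,1\}$, we add a rail from the sources
whose number has bit $\beta$ in that position to the sinks whose number has bit
$1-\beta$ there. Finally, we turn every layer, including its rail nodes, into a
clique. All new edges are free, and there are $O(D\log q)$ new nodes.

Consider two nodes in layers $i\leq j$ that are not of the form $s_a,t_a$. They
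have an admissible path on new edges:
\begin{itemize}
\item If $i=j$, they are adjacent.
\item If $0<i<j<D$, any rail and at most two clique edges give a path with at
most $j-i+2\leq D$ edges.
\item If $0=i<j<D$, the first rail and at most one clique edge give a path with
at most $j+1\leq D$ edges. The case $0<i<j=D$ uses the second rail in the same
way.
\item If $i=0$ and $j=D$, the two nodes belong to different demands. Their
numbers differ in some bit, so a rail joins them with $D$ edges.
\end{itemize}
Hence the instance is $q$-wide.

An admissible $s_a$-$t_a$ path uses no clique edge, because such an edge gains no
layer. If it visits a rail, it must therefore follow that rail from $s_a$
to~$t_a$. But no rail is attached to both of these nodes. So the path is a
directed path of the basic instance, and $\opt\geq Q^{L-1}$.

In the directed case we add every new edge in both directions, and we also add a
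free reverse edge for every edge of the basic instance. The reverse edges give
free admissible paths for the pairs $(t_a,s_a)$. They cannot occur on an
admissible $s_a$-$t_a$ path, so the rest of the argument is unchanged.

\emph{Minimum-cost $D$-spanner.} For every toll $(u,v)$ we add a new node and a
free detour of two edges from $u$ through this node to~$v$. We regard the new
node as lying halfway between the layers of $u$ and~$v$. For every demand we add
an edge $(s_a,t_a)$ of cost~$q$.

A free edge is a free admissible path for its own pair, and a toll has its free
detour. The edge $(s_a,t_a)$ has the $q$ lines of~$a$. Hence the instance is
$q$-wide. A spanner that contains some edge $(s_a,t_a)$ costs at least
$q\geq Q^{L-1}$. Any other spanner contains, for every $a$, an admissible
$s_a$-$t_a$ path that avoids all these edges. A detour edge gains at most half a
layer, so this path is a directed path of the basic instance. Again the cost is
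at least $Q^{L-1}$.
\end{proof}

\begin{revisited}{thm:distance}
For each problem of Definition~\ref{def:hop}, directed or undirected, the
integrality gap of the flow LP on graphs with at most $n$ nodes lies between
$n/2^{O((\log n)^{2/3}\log\log n)}$ and $O(n\log n)$. The lower bound holds with
$D=O(\log n)$. For every fixed $L\geq4$ and $D=4L^3+1$, the gap is
$\Omega(n^{1-7/L})$. Both lower bounds, divided by $2(d+1)$, also hold
for~$\sdp_d$.
\end{revisited}
\begin{proof}
The upper bound is Lemma~\ref{lem:upper}. By Lemma~\ref{lem:wide}, the instances
of Lemma~\ref{lem:transfer} satisfy~\eqref{eq:basic}. Take $r:=L$, so that
$D=4L^3+1$. With $M:=2^L$, the calculation in the proof of
Theorem~\ref{thm:main} gives the first lower bound and $D=O(\log n)$.

For the second lower bound, fix $L$ and let $M$ grow. The number of nodes is
$\Theta(M^{L^2})$, and $K=\Theta(M^3)$. Hence
\[
\frac{\opt}{\lp}\geq\frac{Q^{L-1}}{hK^L}
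=\Omega\bigl(M^{(L-3)(L-1)-3L}\bigr)=\Omega\bigl(n^{1-7/L}\bigr).
\]
The last claim follows from Lemma~\ref{lem:sdp}.
\end{proof}

\end{document}
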